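\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true, breaklinks=true, linkcolor=red, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage[english]{babel}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbf N}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\bE}{\mathbb E}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fH}{\mathfrak H}
\newcommand{\cP}{\mathcal P}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Haagerup and Kazhdan properties]{On the Haagerup and Kazhdan properties of higher dimensional and labelled Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
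Thompson's group $V$ has the Haagerup property. We determine what becomes of this for two families of groups that generalize $V$.
First, we prove that for every $n\geq 2$ any affine isometric action of the Brin--Thompson group $nV$ on a Banach space of nontrivial type has a fixed point. In particular $2V$ has Kazhdan's property (T), which answers a question of Sauer and Schesler. The same holds for every finitely generated twisted Brin--Thompson group other than $V$.
Second, we prove that the labelled Thompson group $C(\fC,\Gamma)\rtimes V$ has the Haagerup property if and only if $\Gamma$ is locally finite, which solves a problem of Brothier.
\end{abstract}

\maketitle

\section*{Introduction}
Let $\fC=\{0,1\}^\N$ be the Cantor space and let $nV$ be the Brin--Thompson group, which acts on $\fC^n$ by changing prefixes in each coordinate, see \cite{Brin04}. Thus $1V$ is the largest of Thompson's groups $F\subset T\subset V$.
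Farley proved that $V$ has the Haagerup property \cite{Farley03}.
Using explicit unitary representations, Brothier and Jones gave direct proofs that $T$ has the Haagerup property and that no group between $[F,F]$ and $V$ has Kazhdan's property (T) \cite{BJ19}. Brothier extended their method to $V$ and to its wreath products over the dyadic rationals \cite{Brothier23}.
In the opposite direction, Sauer and Schesler recently showed that $nV$ has property (T) for all sufficiently large $n$, and asked whether $2V$ has it \cite[Theorem 1.1, Question 1.3]{SS26}.
In this article, we find exactly where the behaviour of $V$ stops, both when coordinates are added and when the leaves of the trees carry labels.

In Section \ref{sec:T}, we treat the groups $nV$ together with the twisted Brin--Thompson groups $DV_\Lambda$ of Belk and Zaremsky \cite{BZ22}, in which a group $\Lambda$ is allowed to permute the set $D$ of coordinates.

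\begin{theorem}\label{theo:A}
Let $G=nV$ with $n\geq 2$, or more generally let $G=DV_\Lambda$ be a finitely generated twisted Brin--Thompson group with $|D|\geq 2$.
Then every affine isometric action of $G$ on a Banach space of nontrivial type has a fixed point. In particular, $G$ has property (T).
\end{theorem}

The spaces of nontrivial type include all uniformly convex spaces, and hence the $L^p$-spaces with $1<p<\infty$. The hypotheses on the group and on the space are optimal, see Remark \ref{rem:optimal}.
By \cite[Theorems A and B]{BZ22}, it follows that every finitely generated group embeds quasi-isometrically in a finitely generated simple group with this fixed point property.
The property was first established by Lafforgue, for $\mathrm{SL}_3$ over a non-archimedean local field and its cocompact lattices \cite{Lafforgue09}.

The idea of passing to a limit of cocycles along an increasing sequence of groups, so that elements with disjoint supports no longer interact, is due to Nitsche \cite{Nitsche26} and was developed in \cite{SS26}. Those papers use harmonic cocycles in Hilbert spaces.
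We keep the dimension fixed and let the number of copies of the Cantor cube grow, so that all the groups of the sequence are isomorphic to $G$, and we replace harmonicity by averaging.
The second coordinate is used in one place: it shows that the limit cocycles are bounded on $G$, by a doubling argument followed by bounded generation in the spirit of \cite{Shalom99}.

In Section \ref{sec:H}, we consider the labelled Thompson group $V(\Gamma)=C(\fC,\Gamma)\rtimes V$, where $C(\fC,\Gamma)$ is the group of locally constant maps from $\fC$ to a group $\Gamma$.
Brothier asked in the introduction of \cite{Brothier23} whether $V(\Gamma)$ has the Haagerup property whenever $\Gamma$ has it. The answer is negative already for $\Gamma=\Z$.
For a clopen set $I\subset\fC$, write $\Gamma_I$ for the group of maps that are constant on $I$ and trivial outside $I$.

\begin{theorem}\label{theo:B}
Let $\Gamma$ be a countable group. Then $V(\Gamma)$ has the Haagerup property if and only if $\Gamma$ is locally finite.
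Moreover, if $\Gamma$ is finitely generated and $\emptyset\neq I\subsetneq\fC$ is clopen, then the pair $(V(\Gamma),\Gamma_I)$ has relative property (T).
\end{theorem}

The locally finite case is an easy consequence of Farley's theorem. The new part is the relative property (T).

\section{Definitions and notations}\label{sec:def}
We describe the groups in a form suited to our proof and refer to \cite{Brin04,BZ22} for details.
Put $\N=\{1,2,\cdots\}$, $[n]=\{1,\cdots,n\}$, and $A^c=\N\setminus A$ for $A\subset \N$.
Let $D$ be a nonempty countable set and $\Lambda$ a countable group of permutations of $D$. Then $\Lambda$ acts on $X=\fC^D$ by permuting coordinates.
A \emph{multiword} is a family $u=(u_d)_{d\in D}$ of finite binary words, all but finitely many of which are empty. For $x\in X$ we put $ux=(u_dx_d)_{d\in D}$.
In the space $\N\times X$, the sets $X_i=\{i\}\times X$ are called \emph{blocks} and the sets $\{i\}\times uX$ are called \emph{bricks}. We write $X_A=A\times X$.

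A homeomorphism between compact open subsets of $\N\times X$ is \emph{admissible} if its domain is a finite disjoint union of bricks on each of which it has the form
$$(i,ux)\mapsto (j,v\lambda(x)) \text{ with } \lambda\in\Lambda.$$
The element $\lambda$ is the \emph{twist} at the points of this brick. It depends only on the germ of the map and is multiplicative under composition. A map is \emph{untwisted} if all its twists are trivial.
For a clopen set $U\subset\N\times X$, let $G(U)$ be the group of homeomorphisms of $\N\times X$ that are admissible on some compact open subset of $U$ and are the identity elsewhere. Put $G_A=G(X_A)$.
The group $G:=G_{\{1\}}$, viewed as acting on $X$, is the twisted Brin--Thompson group $DV_\Lambda$. It is $nV$ when $|D|=n$ and $\Lambda$ is trivial.
The group $G$ is simple, and it is finitely generated if and only if $\Lambda$ is finitely generated and has finitely many orbits in $D$, see \cite{Brin10} and \cite[Theorem A and Section 3]{BZ22}.

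Any two nonempty compact open sets can be cut into the same number of bricks, so there is an untwisted admissible homeomorphism between them.
Hence, if $U$ is nonempty, compact and open, then $G(U)\cong G$, and any admissible homeomorphism between two proper clopen subsets of $U$ extends to an element of $G(U)$. We use these facts without further mention.
A \emph{transposition} exchanges two disjoint compact open sets by an admissible map and its inverse, and is the identity elsewhere.
By simplicity, each $G(U)$ is perfect and is generated by its transpositions.
Cutting transpositions along the blocks, we see that $G_A$ is generated by the groups $G_{\{i,j\}}$ with $i,j\in A$.
The group $\Sigma_A$ of finitely supported permutations of $A$ is viewed as the subgroup of $G_A$ that permutes the blocks.

Until Section \ref{sec:H}, Banach spaces are real and representations are linear and isometric.
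An affine isometric action of a group $H$ on $E$ is written $h\cdot\xi=\pi(h)\xi+b(h)$, where $\pi$ is a representation and $b$ is a cocycle.
The word \emph{invariant} always refers to $\pi$ and the word \emph{fixed} to the affine action.
We extend $\pi$ and $b$ linearly to the group ring $\R[H]$, which contains the set $\Prob(H)$ of finitely supported probability measures.
For $\mu,\nu\in\Prob(H)$ we have $b(\nu\mu)=b(\nu)+\pi(\nu)b(\mu)$. Therefore $b((t-1)\mu)=t\cdot b(\mu)-b(\mu)$ for $t\in H$, and
\begin{equation}\label{equa:commute}
b((t-1)\nu\mu)=\pi(\nu)\,b((t-1)\mu) \text{ if } t\nu=\nu t.
\end{equation}
The space of \emph{coinvariants} $E_H$ is the quotient of $E$ by the closed span of the vectors $\pi(h)\xi-\xi$. Any representation commuting with $\pi(H)$ descends to it.
We fix a free ultrafilter $\omega$ on $\N$ and write $E^\omega\supset E$ for the ultrapower.

Let $\ep=(\ep_1,\cdots,\ep_n)$ be uniformly distributed on $\{\pm1\}^n$. The space $E$ has \emph{nontrivial type} if there are $p>1$ and $C$ such that
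$$\Big(\bE\Big\Vert\sum_{k}\ep_k\xi_k\Big\Vert^2\Big)^{1/2}\leq C\Big(\sum_k\Vert\xi_k\Vert^p\Big)^{1/p} \text{ for all } n \text{ and } \xi_1,\cdots,\xi_n\in E.$$
This property passes to quotients, to ultrapowers, to equivalent norms and to $E\oplus\R$.
It also passes to the dual $E^*$, by classical theorems of Giesy and Pisier \cite[Chapter 13]{DJT95}.
Choose $p,C$ that work for both $E$ and $E^*$ and put $\de_n=Cn^{1/p-1}$, so that $\de_n\to0$.
For all $\xi_1,\cdots,\xi_n\in E$ and $f:\{\pm1\}^n\to E$ we have
\begin{align}
\min_\ep\Big\Vert\frac1n\sum_k\ep_k\xi_k\Big\Vert&\leq\de_n\max_k\Vert\xi_k\Vert,\label{equa:type}\\
\min_k\Vert\bE[\ep_kf(\ep)]\Vert&\leq\de_n\max_\ep\Vert f(\ep)\Vert.\label{equa:dual}
\end{align}
The first inequality is immediate. For the second one, take unit functionals $\phi_k$ norming the vectors $\bE[\ep_kf(\ep)]$. The sum of the norms of these vectors is then $\bE\langle f(\ep),\sum_k\ep_k\phi_k\rangle\leq Cn^{1/p}\max\Vert f\Vert$.

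\section{Kazhdan's property (T)}\label{sec:T}
By the Delorme--Guichardet theorem, a countable group has property (T) exactly when all its affine isometric actions on Hilbert spaces have a fixed point \cite[Section 2.12]{BHV08}. So only the first assertion of Theorem \ref{theo:A} needs a proof.
\emph{All Banach spaces in this section have nontrivial type}, and $\de_n$ refers to the space under consideration.
These spaces need not be reflexive, and we start with three lemmas that take the place of the mean ergodic theorem.

\begin{lemma}\label{lem:copies}
Let $\pi$ be a representation of $G(U)$ on $E$ and let $W_1,\cdots,W_n\subset U$ be disjoint nonempty compact open sets.
Assume that, for each $2\leq k\leq n$, the vector $\xi\in E$ is invariant under a transposition $\sigma_k$ exchanging $W_1$ and $W_k$.
If $\tau\in G(W_1)$ is an involution and $\tau_k=\sigma_k\tau\sigma_k$, then
$$\Big\Vert\pi\Big((1-\tau)\prod_{k=2}^n\frac{1+\tau_k}{2}\Big)\xi\Big\Vert\leq2\de_n\Vert\xi\Vert.$$
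In particular, let $R\subset U\setminus W_1$ be clopen and assume that for every $n$ such $W_2,\cdots,W_n$ can be found inside $R$. Then the image of $\xi$ in $E_{G(R)}$ is $G(W_1)$-invariant.
\end{lemma}
\begin{proof}
Put $\tau_1=\tau$. The $\tau_k$ are commuting involutions. For $f(\ep)=\pi(\prod_{k:\ep_k=-1}\tau_k)\xi$ we have
$$\bE[\ep_kf(\ep)]=\pi\Big(\frac{1-\tau_k}2\prod_{j\neq k}\frac{1+\tau_j}2\Big)\xi.$$
The isometry $\pi(\sigma_k)$ sends the first of these vectors to the $k$th one. Hence they all have the same norm and \eqref{equa:dual} gives the inequality.
If $\tau_2,\cdots,\tau_n\in G(R)$, then the vector in the statement has the same image in $E_{G(R)}$ as $\xi-\pi(\tau)\xi$. Letting $n\to\infty$, we find that this image is zero. This concludes the proof since involutions generate $G(W_1)$.
\end{proof}

Let $\emptyset\neq Y\subsetneq U$ be compact open sets. Say that $(g_1,\cdots,g_n)\in G(U)^n$ \emph{spreads} $Y$ if the sets $g_kY$ are pairwise disjoint and their union, called the \emph{range} of the tuple, is not all of $U$.
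Every nonempty proper clopen subset of $U$ is the range of such a tuple.

\begin{lemma}\label{lem:spread}
Let $\pi$ be a representation of $G(U)$ and $\xi$ a $G(U\setminus Y)$-invariant vector. If $(g_1,\cdots,g_n)$ spreads $Y$, then the $G(U)$-orbit of $\frac1n\sum_k\pi(g_k)\xi$ has diameter at most $6\de_n\Vert\xi\Vert$.
\end{lemma}
\begin{proof}
Observe that $\pi(g)\xi$ depends only on the restriction of $g$ to $Y$.
Consider two tuples $(g_k),(g'_k)$ that spread $Y$ and have disjoint ranges, and put $\xi_k=\pi(g_k)\xi-\pi(g_k')\xi$.
The transposition that exchanges $g_kY$ and $g'_kY$ by means of $g_k'g_k^{-1}$ changes the sign of $\xi_k$ and preserves the other $\xi_j$.
So $\Vert\sum_k\ep_k\xi_k\Vert$ does not depend on $\ep$, and by \eqref{equa:type} the averages given by the two tuples are at distance at most $2\de_n\Vert\xi\Vert$.
If the two tuples have arbitrary ranges $Q,Q'$, choose disjoint nonempty clopen sets $Z\subset U\setminus Q$ and $Z'\subset U\setminus Q'$ and pass through tuples with ranges $Z$ and $Z'$. This gives the bound $6\de_n\Vert\xi\Vert$.
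Finally, $(hg_1,\cdots,hg_n)$ spreads $Y$ for any $h\in G(U)$.
\end{proof}

\begin{lemma}\label{lem:ergodic}
Let $U$ be a nonempty clopen set, $H=G(U)$, and $\pi$ a representation of $H$ on $E$.
\begin{enumerate}
\item There are $\mu_j\in\Prob(H)$ such that $\Vert\pi(\mu_j(h-1))\Vert\to0$ for all $h\in H$. They satisfy $\limsup_j\Vert\pi(\mu_j)\xi\Vert\leq\Vert\xi\Vert_{E_H}$ for all $\xi\in E$.
\item If $b$ is a bounded cocycle for $\pi$, then there are $\mu_j\in\Prob(H)$ such that the point $(b(\mu_j))_j$ of $E^\omega$ is fixed by $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
We claim that there are $\mu_j\in\Prob(H)$ with $\Vert\pi((h-1)\mu_j)\Vert\to0$ for all $h\in H$.
As $H$ is countable, it suffices to make finitely many of these norms arbitrarily small, so we may assume that $U$ is compact.
Fix a clopen set $\emptyset\neq W\subsetneq U$.
Given involutions $t_1,\cdots,t_r\in G(W)$ and $n\geq2$, choose transpositions $\sigma_{a,k}$, for $a\leq r$ and $2\leq k\leq n$, exchanging $W$ with pairwise disjoint subsets of $U\setminus W$.
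They generate a finite symmetric group, whose uniform measure we denote by $\sigma$. Put
$$\nu=\Big(\prod_{a,k}\frac{1+\sigma_{a,k}t_a\sigma_{a,k}}2\Big)\sigma.$$
The factors inside the brackets commute with each other and with $G(W)$, so Lemma \ref{lem:copies} gives $\Vert\pi((t_a-1)\nu)\Vert\leq2\de_n$ for all $a$.
Since involutions generate $G(W)$ and $gg'-1=g(g'-1)+(g-1)$, we obtain $\nu_j\in\Prob(H)$ with $\Vert\pi((g-1)\nu_j)\Vert\to0$ for all $g\in G(W)$.
For any unit vectors $\xi_j$, the vector $(\pi(\nu_j)\xi_j)_j\in E^\omega$ is therefore $G(W)$-invariant.
If $(g_1,\cdots,g_n)$ spreads $U\setminus W$ and $\kappa=\frac1n\sum_kg_k$, then Lemma \ref{lem:spread} applied in $E^\omega$ gives
$$\lim_{j\to\omega}\Vert\pi((h-1)\kappa\nu_j)\Vert\leq6\de_n \text{ for all } h\in H.$$
This proves the claim.

Applying the claim to the dual representation and taking adjoints gives the sequence in (1). The contractions $\pi(\mu_j)$ then tend to zero pointwise on the kernel of $E\to E_H$, which gives the inequality.
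For (2), consider the linear action $h(\xi,r)=(\pi(h)\xi+rb(h),r)$ on $E\oplus\R$. It is uniformly bounded, hence isometric for an equivalent norm. The claim, evaluated at the vector $(0,1)$, gives $b((h-1)\mu_j)\to0$ for all $h\in H$.
\end{proof}

Say that a cocycle $b$ of $G_\N$ is \emph{symmetric} if it vanishes on $\Sigma_\N$.
Say that it is \emph{local} if it is symmetric and $b(g)$ is $G_{A^c}$-invariant for every finite $A\subset\N$ and every $g\in G_A$.
The next lemma is the step that fails for $V$.

\begin{lemma}\label{lem:bounded}
If $|D|\geq2$, then every local cocycle is bounded on $G_A$ for each finite $A\subset \N$.
\end{lemma}
\begin{proof}
Put $\ell(g)=\Vert b(g)\Vert$ and call a subset of $G_\N$ \emph{bounded} if $\ell$ is bounded on it. Finite sets are bounded, and so are inverses and finite products of bounded sets.
The groups $G_A$ with $A$ finite and nonempty are conjugate, so it suffices to show that $G=G_{\{1\}}$ is bounded.

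For $g\in G$ and a finite set $J\subset \N$, let $g^J$ act as $g$ on each block $X_i$ with $i\in J$ and trivially elsewhere. Thus $g^{\{1\}}=g$.
By locality $b(g^J)=\sum_{i\in J}b(g^{\{i\}})$, and by symmetry $\ell(g^J)$ depends only on $g$ and $|J|$.
Fix $N$ with $\de_N\leq1/4$ and apply \eqref{equa:dual} to $f(\ep)=b(g^{J})$, where $J=\{i\leq N:\ep_i=1\}$. Since $\bE[\ep_if(\ep)]=\frac12b(g^{\{i\}})$, we get
$\ell(g)\leq\frac12\max_{1\leq k\leq N}\ell(g^{[k]})$.
Consequently, for any bounded set $B\subset G_\N$,
\begin{equation}\label{equa:doubling}
\text{if } g^{[k]}\in BgB \text{ for all } 1\leq k\leq N, \text{ then } \ell(g)\leq2\sup_B\ell.
\end{equation}

\emph{Step 1: fibrewise maps.}
Split $D$ into two nonempty parts $D',D''$ and write $X=Y\times Z$ with $Y=\fC^{D'}$ and $Z=\fC^{D''}$.
Let $L^Y\subset G_\N$ be the group of untwisted elements given by multiwords supported in $D'$. They have the form $(i,y,z)\mapsto(p(i,y),z)$. Define $L^Z$ in the same way.
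Let $K^Z\subset G$ be the group of maps $g(y,z)=(y,\gamma_y(z))$, where $y\mapsto\gamma_y$ is locally constant with values in the untwisted group $D''V$. Define $K^Y$ in the same way.

Let $g\in K^Z$ and let $\cP$ be a clopen partition of $Y$ on whose pieces $\gamma_y$ is constant. For $k\leq N$, choose $p_{\cP,k}\in L^Y\cap G_{[N+1]}$ that maps $\{1\}\times P\times Z$ onto $[k]\times P\times Z$ for all $P\in\cP$. Then
$$g^{[k]}=p_{\cP,k}\,g\,p_{\cP,k}^{-1}.$$
If $g\in L^Z\cap G$ we may take $\cP=\{Y\}$, so that only finitely many conjugating elements occur. By \eqref{equa:doubling}, the group $L^Z\cap G$ is bounded, and so is its conjugate $L^Z\cap G_{[N+1]}$.
Exchanging the roles of $Y$ and $Z$, we find that $L^Y\cap G_{[N+1]}$ is bounded.
We can now apply \eqref{equa:doubling} with arbitrary partitions $\cP$, and this shows that $K^Z$ is bounded. Likewise $K^Y$ is bounded.

\emph{Step 2: untwisted elements.}
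Fix clopen sets $\emptyset\neq Y_0\subsetneq Y$ and $\emptyset\neq Z_0\subsetneq Z$. Let $g\in G$ be untwisted and supported in $Y_0\times Z_0$. On this set it is given by
$$(u_ky,v_kz)\mapsto(u_k'y,v_k'z),\quad 1\leq k\leq r,$$
for two partitions of $Y_0\times Z_0$ into bricks.
Choose multiwords $c_1,\cdots,c_r$ such that the sets $c_kZ$ are disjoint and contained in $Z_0$.
For $y_0\in Y$, consider the set of indices $k$ such that $y_0\in u_kY$. The corresponding sets $v_kZ$ are disjoint and contained in $Z_0$, so the corresponding maps $v_kz\mapsto c_kz$ have a common extension in $D''V$. We choose it to depend only on this set of indices.
This defines $f\in K^Z$ with $f(u_ky,v_kz)=(u_ky,c_kz)$ for all $k$.
In the same way we find $f'\in K^Z$ and $h\in K^Y$ such that
$$f'(u'_ky,v'_kz)=(u'_ky,c_kz) \text{ and } h(u_ky,c_kz)=(u_k'y,c_kz).$$
The element $a=(f')^{-1}hf$ lies in the bounded set $K^ZK^YK^Z$ and agrees with $g$ on $Y_0\times Z_0$.
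Let $\tau$ be the transposition exchanging $(1,x)$ and $(2,x)$ for $x\in Y_0\times Z_0$. It commutes with $g^{-1}a$, and thus
$$a\tau a^{-1}\tau=g\,(g^{-1})^{\{2\}}.$$
In $E_{G_{\{2\}}}$ the restriction of $b$ to the perfect group $G_{\{2\}}$ becomes a homomorphism, so it vanishes. Hence $b(a\tau a^{-1}\tau)=b(g)+b((g^{-1})^{\{2\}})$ has the same image as $b(g)$ in that quotient.
Since $b(g)$ is $G_{\{2\}}$-invariant, Lemma \ref{lem:ergodic}(1) gives $\ell(g)\leq\ell(a\tau a^{-1}\tau)$, which is bounded independently of $g$.
Conjugating by one untwisted element, we conclude that the untwisted elements of $G_{[N+1]}$ form a bounded set $B$.

\emph{Step 3: twists.}
Let $g\in G$ and let $\cP$ be a clopen partition of $X$ on whose pieces the twist of $g$ is constant. For $k\leq N$, choose $q\in B$ mapping $\{1\}\times P$ onto $[k]\times P$ for all $P\in\cP$.
Then $g^{[k]}q$ and $g$ have the same twist at every point, so $g^{[k]}qg^{-1}\in B$. Therefore $g^{[k]}\in BgB$, and \eqref{equa:doubling} shows that $G$ is bounded.
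\end{proof}

We now show that averaging separately over two pairs of blocks, and over some distant blocks, gives a point that is almost fixed even by elements that mix the two pairs.
For $\mu\in\Prob(G_{\{1,2\}})$, let $\mu'\in\Prob(G_{\{3,4\}})$ be its conjugate by the permutation $(13)(24)$.

\begin{lemma}\label{lem:pairs}
Assume that $|D|\geq2$. Let $b$ be a symmetric cocycle of $G_\N$ and let $S'\subset G_{[4]}$ be finite. Then there are $\mu\in\Prob(G_{\{1,2\}})$ and $\nu\in\Prob(G_{[4]^c})$ such that
$$\Vert\pi(\nu)\,b((t-1)\mu\mu')\Vert<1/4 \text{ for all } t\in S'.$$
\end{lemma}
\begin{proof}
Suppose first that $b$ is local. Put $A_0=\{5\}$ and $A_i=[i]\cup\{5\}$ for $1\leq i\leq4$.
By Lemmas \ref{lem:bounded} and \ref{lem:ergodic}(2), there is a point $w_i\in E^\omega$ that is fixed by $G_{A_i}$ and is represented by convex combinations of $b(G_{A_i})$. By locality it is $G_{A_i^c}$-invariant.
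For $1\leq i\leq 4$, the vector $d_i=w_i-w_{i-1}$ is then invariant under both $G_{A_{i-1}}$ and $G_{A_i^c}$.
Put $W_1=X_{[4]\setminus\{i\}}$. There are arbitrarily many admissible maps on $W_1$ with disjoint images that send the blocks of index less than $i$ into $X_5$ and the other blocks into $X_6$.
The associated transpositions lie in $G_{A_{i-1}}\times G_{A_i^c}$ and so preserve $d_i$.
By Lemma \ref{lem:copies}, the image of $d_i$ in
$$\widehat E:=(E^\omega)_{G_{[4]^c}}$$
is $G_{[4]\setminus\{i\}}$-invariant.

We work in $\widehat E$, on which $G_{[4]}$ acts, and keep the same names for the images of vectors.
The point $w_4=w_0+d_1+\cdots+d_4$ is fixed by $G_{[4]}$ and $w_0$ is $G_{[4]}$-invariant. Hence
\begin{equation}\label{equa:sum}
b((t-1)\mu\mu')=-\sum_{i=1}^4\pi((t-1)\mu\mu')d_i \text{ for } t\in G_{[4]},\ \mu\in\Prob(G_{\{1,2\}}).
\end{equation}
Let $(\mu_j)$ be given by Lemma \ref{lem:ergodic}(1) for $G_{\{1,2\}}$ acting on $\widehat E$.
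Fix $i\in\{1,2\}$ and $n\geq 1$, choose $g_1,\cdots,g_n\in G_{\{1,2\}}$ such that the sets $g_kX_i$ are disjoint, and put $\eta=\frac1n\sum_k\pi(g_k)d_i$.
By Lemma \ref{lem:spread} with $U=X_{[4]}$ and $Y=X_i$, the $G_{[4]}$-orbit of $\eta$ has diameter at most $6\de_n\Vert d_i\Vert$.
Since $\pi(\mu_j)(d_i-\eta)\to0$ and $\mu_j$ commutes with $\mu_j'$, we obtain
$$\limsup_j\Vert\pi((t-1)\mu_j\mu_j')d_i\Vert\leq6\de_n\Vert d_i\Vert.$$
As $n$ is arbitrary, the left hand side is zero. The same argument with $\mu_j'$ applies to $i\in\{3,4\}$.
Thus, for $\mu=\mu_j$ with $j$ large, the vectors \eqref{equa:sum} with $t\in S'$ have norm less than $1/4$ in $\widehat E$. Lemma \ref{lem:ergodic}(1) for $G_{[4]^c}$ acting on $E^\omega$ then provides $\nu$.

Now let $b$ be any symmetric cocycle. Split $\N$ into two infinite sets $M$ and $R$ with $[4]\subset M$.
Let $A\subset M$ be finite and $g\in G_A$. For $\sigma\in\Sigma_{A^c}$ we have $\pi(\sigma)b(g)=b(\sigma g)=b(g\sigma)=b(g)$.
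Any finite set $B\subset M\setminus A$ can be exchanged with arbitrarily many disjoint subsets of $R$ by elements of $\Sigma_{A^c}$. So, by Lemma \ref{lem:copies}, the image of $b(g)$ in $E_{G_R}$ is $G_B$-invariant.
In other words, once $M$ is renumbered increasingly, $b$ induces a local cocycle of $G_M$ with values in $E_{G_R}$.
The first case gives $\mu$ and $\nu_1\in\Prob(G_{M\setminus[4]})$ for which the required inequalities hold in $E_{G_R}$.
By Lemma \ref{lem:ergodic}(1), they hold in $E$ for $\nu=\nu_2\nu_1$ with a suitable $\nu_2\in\Prob(G_R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:A}]
Suppose that $G$ has an affine isometric action on $E$ without a fixed point. Let $S$ be a finite generating set of $G_{\{1,2\}}\cong G$.
For $s\in S$ and $i\neq j$, let $s_{ij}$ be the conjugate of $s$ by any permutation sending $(1,2)$ to $(i,j)$.

We begin with a standard rescaling argument.
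For each $m\geq1$, transport the action to the isomorphic group $G_{[2m]}$, which is generated by $S$ and $\Sigma_{[2m]}$.
The function $e(x)=\max_{s\in S}\Vert s\cdot x-x\Vert$ is continuous and does not vanish on the nonempty closed set $E_m$ of points fixed by $\Sigma_{[2m]}$.
There is $x\in E_m$ such that $e(y)\geq e(x)/2$ for all $y\in E_m$ with $\Vert y-x\Vert\leq m^2e(x)$. Indeed, otherwise we could construct inductively a Cauchy sequence in $E_m$ along which $e$ tends to zero.
Move the origin to $x$ and rescale by $1/e(x)$. We obtain an action $(\pi_m,b_m)$ of $G_{[2m]}$ on $E$ such that $b_m$ vanishes on $\Sigma_{[2m]}$, $\max_{s\in S}\Vert b_m(s)\Vert=1$, and
\begin{equation}\label{equa:uniform}
\max_{s\in S}\Vert s\cdot y-y\Vert\geq1/2 \text{ for every $\Sigma_{[2m]}$-fixed $y$ with } \Vert y\Vert\leq m^2.
\end{equation}

Any $g\in G_\N$ is a word in $S^{\pm1}$ and $\Sigma_\N$, so the sequence $b_m(g)$, defined for large $m$, is bounded.
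Hence $\pi=(\pi_m)_m$ and $b=(b_m)_m$ define a representation of $G_\N$ on $E^\omega$ and a symmetric cocycle.
Apply Lemma \ref{lem:pairs} to $S'=\{s_{ij}:s\in S,\ i,j\in[4],\ i\neq j\}$ to obtain $\mu$ and $\nu$.
Choose $L\geq3$ such that $\nu$ is supported in $G_{\{5,\cdots,2L\}}$, and let $\mu_k$ be the conjugate of $\mu$ by a permutation sending $(1,2)$ to $(2k-1,2k)$.
There is a constant $C$ such that $\Vert b_m(\nu)\Vert\leq C$ and $\Vert b_m(\mu_k)\Vert=\Vert b_m(\mu)\Vert\leq C$ for all $m\geq L$ and $k\leq m$. Moreover, for infinitely many $m$,
\begin{equation}\label{equa:quarter}
\Vert\pi_m(\nu)\,b_m((t-1)\mu_1\mu_2)\Vert<1/4 \text{ for all } t\in S'.
\end{equation}

Take such an $m>L$ and put
$$z=b_m(\nu\mu_1\mu_2\mu_{L+1}\mu_{L+2}\cdots\mu_m).$$
The product has at most $m$ factors, so $\Vert z\Vert\leq Cm$.
The factors are supported on disjoint sets of blocks. Hence they commute, and each $s_{ij}$ commutes with all but at most two of them. By \eqref{equa:commute},
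$$\Vert s_{ij}\cdot z-z\Vert\leq1+4C \text{ for all } s\in S \text{ and distinct } i,j\in[2m].$$
If $i,j\in[4]$, then \eqref{equa:commute} and \eqref{equa:quarter} give the better bound $1/4$.
The point $z$ is fixed by the permutations of the ordered pairs $(2k-1,2k)$ with $k\in\{1,2,L+1,\cdots,m\}$. So the bound $1/4$ holds whenever $i,j\notin\{5,\cdots,2L\}$, which excludes a proportion at most $2L/m$ of the pairs $(i,j)$.
Let $y$ be the average of the points $\sigma\cdot z$ over $\sigma\in\Sigma_{[2m]}$. It is fixed by $\Sigma_{[2m]}$, it has norm at most $Cm$, and
$$\Vert s\cdot y-y\Vert\leq\frac1{2m(2m-1)}\sum_{i\neq j}\Vert s_{ij}\cdot z-z\Vert\leq\frac14+(1+4C)\frac{2L}m \text{ for all } s\in S.$$
For large $m$ this contradicts \eqref{equa:uniform}.
\end{proof}

\begin{remark}\label{rem:optimal}
If $|D|=1$, then $G=V$ has the Haagerup property. Since countable Kazhdan groups are finitely generated, $DV_\Lambda$ has property (T) if and only if it is finitely generated and $|D|\geq2$.
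If a Banach space does not have nontrivial type, then $\ell^1$ embeds isometrically in its ultrapower, by a theorem of Pisier \cite[Chapter 13]{DJT95}. An infinite group $G$ has no fixed point in the affine hyperplane $\{f\in\ell^1(G):\sum f=1\}$.
So Theorem \ref{theo:A} holds for no larger class of Banach spaces that is stable under ultrapowers and closed subspaces.
\end{remark}

\section{Haagerup property}\label{sec:H}
The Haagerup property of a countable group amounts to the existence of a unitary representation that has almost invariant vectors and whose coefficients vanish at infinity. It passes to subgroups and to increasing unions \cite{CCJJV01}.
A pair of groups $H\supset K$ has relative property (T) if every unitary representation of $H$ with almost invariant vectors has a nonzero $K$-invariant vector. If $K$ is infinite, this prevents $H$ from having the Haagerup property.

If $\Gamma$ is finite, then $V(\Gamma)$ acts faithfully on $\Gamma\times\fC$ by $(fv)(\gamma,x)=(f(vx)\gamma,vx)$, where $f\in C(\fC,\Gamma)$ and $v\in V$.
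These maps are admissible homeomorphisms of a union of $|\Gamma|$ blocks with $|D|=1$, so $V(\Gamma)$ embeds in $V$.
By Farley's theorem \cite{Farley03}, $V(\Gamma)$ thus has the Haagerup property whenever $\Gamma$ is locally finite.
Any other group contains an infinite finitely generated subgroup, so it remains to prove the second assertion of Theorem \ref{theo:B}.

Let $\Gamma$ be finitely generated. Fix a symmetric $\mu\in\Prob(\Gamma)$ whose support generates $\Gamma$ and such that $\mu(e)\geq1/2$.
For a unitary representation $\rho$ of $\Gamma$, the Laplacian $\Delta=1-\rho(\mu)$ satisfies $0\leq\Delta\leq1$, and its kernel is the space of invariant vectors. If $\gamma$ has law $\mu^n$, then
\begin{equation}\label{equa:walk}
\bE\,(\rho(\gamma)-1)^*(\rho(\gamma)-1)=2(1-(1-\Delta)^n).
\end{equation}
Note that $\frac12\min(1,nx)\leq1-(1-x)^n\leq\min(1,nx)$ for $0\leq x\leq1$.
The next lemma bounds one random walk seen in two commuting representations as if we had two independent walks.

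\begin{lemma}\label{lem:decoupling}
There is a constant $C$ depending only on $\mu$ with the following property. If $\rho_1,\rho_2$ are commuting unitary representations of $\Gamma$ on $\fH$ with Laplacians $\Delta_1,\Delta_2$, if $\eta\in\fH$ and if $\gamma$ has law $\mu^n$ with $n\geq1$, then
$$\bE\Vert(\rho_1(\gamma)-1)(\rho_2(\gamma)-1)\eta\Vert^2\leq C\langle\min(1,n\Delta_1)\min(1,n\Delta_2)\eta,\eta\rangle.$$
\end{lemma}
\begin{proof}
Cut the spectrum of each $\Delta_i$ at $1/n$. At the cost of a factor $4$, we may assume that $\eta$ lies in one of the four joint spectral subspaces.
If $\Delta_1>1/n$ on this subspace, the inequality follows from $\Vert\rho_1(\gamma)-1\Vert\leq2$ and \eqref{equa:walk}. The same goes for $\Delta_2$.
So assume that $\Delta_1,\Delta_2\leq1/n$ on it.

Put $a(g)=\rho_1(g)-1$, $c(g)=\rho_2(g)-1$ and $q=\langle\Delta_1\Delta_2\eta,\eta\rangle^{1/2}$, and write $\Vert\cdot\Vert_2$ for the $L^2$-norm of a random vector.
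Let $u_k=\Vert a(h)c(h)\eta\Vert_2$, where $h$ has law $\mu^k$. We must bound $u_n$ by a constant times $nq$.
Let $0\leq k<n$ and let $h,s$ be independent with laws $\mu^k,\mu$. Then $h^{-1}s$ has law $\mu^{k+1}$ and $\rho_1(h)a(h^{-1}s)=a(s)-a(h)$, and similarly for $c$. Hence
$$u_{k+1}=\Vert a(h)c(h)\eta+\zeta\Vert_2, \text{ where } \zeta=\big(a(s)c(s)-a(s)c(h)-a(h)c(s)\big)\eta.$$
Let $\theta$ be the smallest nonzero mass of $\mu$ and $s'$ an independent copy of $s$. By \eqref{equa:walk},
\begin{align*}
\Vert a(s)c(s)\eta\Vert_2^2&\leq\theta^{-1}\Vert a(s)c(s')\eta\Vert_2^2=4\theta^{-1}q^2,\\
\Vert a(s)c(h)\eta\Vert_2^2&\leq4kq^2,\\
\Vert\bE_s\,a(s)c(h)\eta\Vert_2^2&=\Vert c(h)\Delta_1\eta\Vert_2^2\leq2k\langle\Delta_2\Delta_1^2\eta,\eta\rangle\leq2q^2,
\end{align*}
where $\bE_s$ is the expectation in $s$ only. The last two bounds also hold for $a(h)c(s)\eta$.
With $C_1=4+2\theta^{-1/2}$ we get $\Vert\zeta\Vert_2\leq C_1\sqrt nq$ and $\Vert\bE_s\zeta\Vert_2\leq C_1q$. Since $a(h)c(h)\eta$ does not depend on $s$,
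$$u_{k+1}^2\leq u_k^2+2C_1qu_k+C_1^2nq^2.$$
As $u_0=0$, the number $u=\max_{k\leq n}u_k$ satisfies $u^2\leq2C_1nqu+(C_1nq)^2$. Therefore $u\leq3C_1nq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:B}]
Let $\pi$ be a unitary representation of $V(\Gamma)$ on $\fH$ with almost invariant unit vectors $\xi_j$.
For a clopen set $\emptyset\neq I\subsetneq\fC$, let $\gamma_I\in\Gamma_I$ be the map with value $\gamma$ on $I$, and let $\Delta_I$ be the Laplacian of $\gamma\mapsto\pi(\gamma_I)$.
The groups $\Gamma_I$ are all conjugate. Assume for a contradiction that they have no nonzero invariant vector, so that every $\Delta_I$ is injective.
The state $\varphi(x)=\lim_{j\to\omega}\langle x\xi_j,\xi_j\rangle$ on $B(\fH)$ is invariant under conjugation by $\pi(V)$ and vanishes on each $\Delta_I$.
The Laplacians of disjoint sets commute. Moreover, $V$ acts transitively on the $r$-tuples $(K_1,\cdots,K_r)$ of disjoint nonempty clopen sets that do not cover $\fC$. Hence, for a bounded Borel function $f$,
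\begin{equation}\label{equa:exchange}
\varphi(f(\Delta_{K_1},\cdots,\Delta_{K_r})) \text{ does not depend on the tuple.}
\end{equation}

Choose such a tuple $(I_1,I_2,I_3,J_1,\cdots,J_N)$ and put $\Theta=\Delta_{J_1}+\cdots+\Delta_{J_N}$. We run the random walk for a time that is read from $\Theta$.
Let $Q_n$ be the spectral projection of $\Theta$ for the set $\{t>0:\lceil1/t\rceil=n\}$. Since $\Theta$ is injective, $\sum_{n\geq1}Q_n=1$.
Below, $I$ and $I'$ denote nonempty unions of some of the sets $I_1,I_2,I_3$.
The vectors
$$\big(\gamma\mapsto(\pi(\gamma_I)-1)Q_n\xi_j\big)_{n\geq1}\in\bigoplus_{n\geq1}L^2(\Gamma,\mu^n;\fH),\quad j\geq 1,$$
have norm at most $2$ and define a vector $v_I$ in the ultrapower of this Hilbert space. By \eqref{equa:walk},
$$\Vert v_I\Vert^2=2\varphi\big(1-(1-\Delta_I)^{\lceil1/\Theta\rceil}\big)\geq\varphi\Big(\frac{\Delta_I}{\Delta_I+\Theta}\Big)=\frac1{N+1}.$$
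The last equality follows from \eqref{equa:exchange}, because the $N+1$ ratios obtained by permuting $I,J_1,\cdots,J_N$ add up to one.
By \eqref{equa:exchange} again, the number $\alpha=\Vert v_I\Vert$ does not depend on $I$.

We claim that $I\mapsto v_I$ is almost additive. Let $I,I'$ be disjoint. Then $v_{I\cup I'}-v_I-v_{I'}$ is represented by the vectors $(\pi(\gamma_I)-1)(\pi(\gamma_{I'})-1)Q_n\xi_j$, to which we apply Lemma \ref{lem:decoupling}.
For $0<t\leq1$ and $x\geq0$ we have $\min(1,\lceil1/t\rceil x)\leq\min(1,2x/t)\leq3x/(x+t)$. The part of the spectrum where $\Theta>1$ does not contribute since $\varphi(\Theta)=0$. Thus
$$\Vert v_{I\cup I'}-v_I-v_{I'}\Vert^2\leq9C\,\varphi\Big(\frac{\Delta_I}{\Delta_I+\Theta}\cdot\frac{\Delta_{I'}}{\Delta_{I'}+\Theta}\Big).$$
Now observe that positive numbers $y_1,\cdots,y_{N+2}$ with sum $y$ satisfy
$$\sum_{k\neq l}\frac{y_k}{y-y_l}\cdot\frac{y_l}{y-y_k}\leq6.$$
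Indeed, say that $y_1$ is the largest. The terms with $k,l\neq1$ have denominators at least $y/2$ and add up to at most $4$. The terms with $k=1$ add up to at most $\sum_{l\neq1}y_l/(y-y_1)=1$, and so do those with $l=1$.
Averaging over the permutations of $I,I',J_1,\cdots,J_N$ by means of \eqref{equa:exchange}, we obtain
$$\Vert v_{I\cup I'}-v_I-v_{I'}\Vert\leq\beta, \text{ where } \beta^2=\frac{54C}{(N+1)(N+2)}.$$

Write $v_k=v_{I_k}$. In any Hilbert space,
$$\Vert v_1+v_2+v_3\Vert^2+\sum_k\Vert v_k\Vert^2=\sum_{k<l}\Vert v_k+v_l\Vert^2.$$
If $\alpha>2\beta$, this gives $(\alpha-2\beta)^2+3\alpha^2\leq3(\alpha+\beta)^2$, that is $\alpha^2+\beta^2\leq10\alpha\beta$. So $\alpha\leq10\beta$ in all cases, and
$$\frac1{N+1}\leq\frac{5400\,C}{(N+1)(N+2)}.$$
This is false for large $N$.
\end{proof}

\begin{remark}
The proof permutes clopen sets arbitrarily, and the conclusion fails if $V$ is replaced by $F$.
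Let $\Q_2$ be the set of dyadic rationals of $[0,1)$. Recording the value of a function at the leftmost point of $\fC$ and its jumps at the nonzero dyadic rationals gives an $F$-equivariant isomorphism $C(\fC,\Z)\cong\oplus_{\Q_2}\Z$.
Hence $C(\fC,\Z)\rtimes F$ embeds in the wreath product $\oplus_{\Q_2}\Z\rtimes V$, which has the Haagerup property by \cite[Theorem A]{Brothier23}.
\end{remark}

\end{document}
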